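\documentclass{amsart}
\usepackage[a4paper,hmargin=2.9cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\esc}[1]{\langle #1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Non-smooth isoperimetric regions]{Failure of regularity for isoperimetric regions \\ in contact sub-Riemannian $3$-manifolds}
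\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer in the negative the question of whether isoperimetric regions in contact sub-Riemannian manifolds have smooth boundary. First, we show that on any closed contact $3$-manifold, for an open and dense set of sub-Riemannian metrics, no isoperimetric region of small volume is of class $C^2$. This follows from explicit conditions that the torsion and the Webster curvature must satisfy at any point where $C^2$ stationary surfaces concentrate. Second, we prove that any closed contact $3$-manifold has a smooth metric for which the unique isoperimetric region of a certain volume is bounded by a Lipschitz torus that is nowhere $C^1$. Nowhere $C^1$ isoperimetric boundaries also occur for a real analytic metric on the $3$-torus.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{isoperimetric problem} in a contact sub-Riemannian manifold asks for the sets of least horizontal perimeter among those of a given volume. Solutions exist in the Heisenberg groups $\mathbb{H}^n$, by a theorem of Leonardi and Rigot \cite{lr}, and in any contact manifold that is compact modulo isometries, by a theorem of Galli and Ritor\'e \cite{gr}. They are obtained as sets of finite perimeter. Since the Euler--Lagrange equation is not elliptic, the \emph{regularity of their boundaries} has remained an open problem.

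For a long time the classification of solutions was conditional on this problem. Under a $C^2$ hypothesis, Ritor\'e and Rosales \cite{rr} proved Pansu's conjecture \cite{pansu} in $\mathbb{H}^1$, and Hurtado and Rosales \cite{hr} extended this result to the simply connected Sasakian space forms of negative curvature. The characteristic curves of a solution are known to be regular if its boundary is assumed to be $C^1$ or Lipschitz \cite{chy2,gr2,galli2}. In the opposite direction, $\mathbb{H}^1$ contains non-compact area-minimizing surfaces of low regularity \cite{pauls,chy,mscv,ritore}. These examples do not decide the question for isoperimetric regions. Indeed, Chen, Kao and Lien \cite{ckl1,ckl2} have recently proved Pansu's conjecture without any regularity hypothesis, so that all isoperimetric boundaries in $\mathbb{H}^n$ turn out to be $C^2$.

Our aim is to show that this regularity is a special feature of the model spaces. In dimension three, $C^2$ regularity fails for a generic metric, and $C^1$ regularity can fail at every point of the boundary. We know of no earlier result of either kind.

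The starting point is the construction of Pansu spheres in \cite{hr}. The curves of constant curvature $\la$ leaving a point close up into a sphere when they all meet again. Hurtado and Rosales detect this, without computing the curves, from the zeros of the vertical component $v$ of a Jacobi field, which solves a linear equation of third order \cite[Lem.~3.1]{hr}. They also use $v$ to study singular curves \cite[Thm.~4.10]{hr}. We read this mechanism as an obstruction. In a general contact manifold the equation for $v$ has variable coefficients \cite{galli}. The quadratic expression in $v$ that is conserved in a space form then drifts, at a rate given by the torsion and the curvature. We show that on a small $C^2$ stationary surface the total drift must be non-negative in every direction, while its leading terms have mean zero over the directions. Hence these terms vanish.

In this way we prove in Theorem~\ref{th:obstruction} that compact $C^2$ stationary surfaces, of any genus, can only shrink to a point where the torsion, the horizontal gradient of the Webster curvature, and a component of the derivative of the torsion all vanish. In the Sasakian case the Hessian of the curvature must also be a multiple of the metric. A generic metric has no such points. We deduce in Theorem~\ref{th:generic} that, \emph{for an open and dense set of metrics on any closed contact $3$-manifold, no isoperimetric region of small volume has $C^2$ boundary}. The criterion is explicit. It applies to all non-Sasakian homogeneous examples, and to analytic Sasakian structures arbitrarily close to the standard $3$-sphere. This contrasts with Riemannian geometry, where small isoperimetric regions are smooth and nearly round \cite{mj}, and a non-degenerate critical point of the scalar curvature is surrounded by constant mean curvature spheres \cite{ye}. The failure of refocusing for sub-Riemannian geodesics, which differ from our curves when there is torsion, was studied in \cite{agrachev,egk}.

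Next we turn to $C^1$ regularity. In Theorem~\ref{th:every} we prove that \emph{every closed contact $3$-manifold has a smooth metric for which the unique isoperimetric region of some volume has a nowhere $C^1$ boundary}. Theorem~\ref{th:analytic} gives a real analytic example, without the uniqueness. Thus there is not even a partial regularity theorem in the Euclidean $C^1$ category. As in \cite{pauls,chy,mscv,ritore}, the surfaces are ruled and calibrated. The new point is to make them compact, by letting the rulings run from a repelling closed orbit to an attracting one. The use of a conformal factor to turn a given hypersurface into a global minimizer is in the spirit of the Riemannian constructions of Smale \cite{smale} and Niu \cite{niu}.

The paper has five sections and an appendix. Section~\ref{sec:prelim} collects background material and the Jacobi equation. Section~\ref{sec:small} studies small stationary surfaces, and Section~\ref{sec:generic} applies the outcome to isoperimetric regions. Section~\ref{sec:nowhere} contains the nowhere $C^1$ examples. A diameter estimate is proved in Appendix~\ref{sec:appendix}.

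\section{Preliminaries}
\label{sec:prelim}

\subsection{Contact sub-Riemannian $3$-manifolds}

Throughout, $M$ is a connected $3$-manifold without boundary, $\h$ is an oriented contact distribution, and $g=\esc{\cdot,\cdot}$ is a smooth metric on $\h$. Let $J$ be the positive rotation by a right angle in $\h$. We normalize the contact form $\eta$ by $d\eta(U,U')=2\esc{JU,U'}$ on $\h$, where $d\eta(U,U')=U\eta(U')-U'\eta(U)-\eta([U,U'])$. We extend $g$ so that the Reeb field $T$ is a unit vector normal to $\h$, and we set $JT=0$. In a \emph{Darboux chart} $(z,t)=(x_1,x_2,t)$ we have $\eta=dt+x_1\,dx_2-x_2\,dx_1$ and $T=\ptl_t$.

The \emph{Tanaka--Webster connection} $\nabla$ makes $g$, $J$ and $T$ parallel. For horizontal $U,U'$ its torsion is
\[
\tor(U,U')=2\esc{JU,U'}\,T,\qquad \tor(T,U)=\tau U,\qquad \esc{\tau U,U'}=\tfrac12(\mathcal{L}_Tg)(U,U').
\]
The endomorphism $\tau$ of $\h$ is symmetric and trace-free, and $M$ is \emph{Sasakian} if $\tau=0$. Let $R(U,U')=[\nabla_U,\nabla_{U'}]-\nabla_{[U,U']}$. For a unit horizontal vector $U$, the \emph{Webster curvature} $K$ is given by $4K=\esc{R(JU,U)U,JU}$, and the first Bianchi identity yields
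\begin{equation}
\label{eq:bianchi}
\esc{R(T,U)U,JU}=\esc{(\nabla_U\tau)U,JU}-\esc{(\nabla_{JU}\tau)U,U}.
\end{equation}

If we identify $\h_p$ with $\mathbb{C}$ by means of a positive orthonormal basis, then there are complex numbers $A,B,B_0,D$ such that, for $U,U',W\in\h_p$,
\begin{equation}
\label{eq:components}
\begin{gathered}
\esc{\tau U,U'}=\re(A\,UU'),\qquad dK(W)=\re(D\,W),\\
\esc{(\nabla_W\tau)U,U'}=\re\big((B\,W+B_0\overline{W})\,UU'\big).
\end{gathered}
\end{equation}
Their moduli depend neither on the basis nor on the orientation of $\h$.

\subsection{Volume and perimeter}

We write $|E|$ for the Riemannian volume of $E$. The \emph{perimeter} $P(E)$ is the supremum of $\int_E\divv U$ over the compactly supported horizontal $C^1$ fields with $|U|\leq1$. Let $|\ptl E|$ be the associated measure. By the \emph{boundary} $\ptl E$ we mean its support. If $E$ is bounded by a Lipschitz surface $\Sg$ with unit normal $N$, then $P(E)$ equals the \emph{area} $\int_\Sg|N_h|\,d\Sg$, where $N_h$ is the horizontal part of $N$. An \emph{isoperimetric region} is a set of least perimeter for its volume.

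Suppose that $M$ is closed. Then isoperimetric regions exist for all volumes, and the following facts hold \cite[Sects.~2 and 3]{gr}. A Carnot--Carath\'eodory ball $B_r$ of small radius $r$ has volume comparable to $r^4$, supports a Poincar\'e inequality, and satisfies
\begin{equation}
\label{eq:relative}
\min\{|B_r\cap E|,|B_r\setminus E|\}^{3/4}\leq C\,|\ptl E|(B_r).
\end{equation}
Sets of small volume satisfy
\begin{equation}
\label{eq:isop}
|E|^{3/4}\leq C\,P(E).
\end{equation}
For concentric balls, $m(r):=|E\cap B_r|$ and almost every $r$,
\begin{equation}
\label{eq:cut}
P(E\cap B_r)\leq|\ptl E|(B_r)+m'(r),\qquad P(E\setminus B_r)\leq|\ptl E|(M\setminus B_r)+m'(r).
\end{equation}
The same holds for the sublevel sets of any Lipschitz function, with $m'$ multiplied by the Lipschitz constant. Finally, let $G$ be a compact subset of a connected open set $O$. By applying the Poincar\'e inequality along chains of balls, we find a compact set $G'\subset O$ and a constant $C$ such that, for all $E$,
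\begin{equation}
\label{eq:chain}
\min\{|G\cap E|,|G\setminus E|\}\leq C\,|\ptl E|(G').
\end{equation}

\subsection{Curves of constant curvature and Jacobi fields}

The \emph{curvature} $k$ of a $C^2$ horizontal curve $\ga$ of unit speed is defined by $\nabla_{\dot\ga}\dot\ga=k\,J\dot\ga$. We call $\ga$ a \emph{$\la$-curve} if $k$ is the constant $2\la$. Reversing the direction of $\ga$, or the orientation of $\h$, changes the sign of $\la$.

Let $F(\eps,s)$ be a family of $\la$-curves whose initial points and velocities are $C^1$ in $\eps$. We write
\[
Z:=\ptl_sF,\qquad V:=\ptl_\eps F=\alpha\,Z+\beta\,JZ+v\,T,\qquad \nabla_VZ=\psi\,JZ,
\]
and we set $a:=\esc{\tau Z,Z}$, $b:=\esc{\tau Z,JZ}$ and $\mu:=\esc{R(T,Z)Z,JZ}$. In this subsection primes denote derivatives in $s$. The equation \eqref{eq:jacobi} below goes back to \cite{rr} in $\mathbb{H}^1$, and to \cite[Prop.~4.3]{galli} in general. We derive it because its exact coefficients will matter.

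\begin{lemma}
\label{lem:jacobi}
We have
\begin{equation}
\label{eq:system}
v'=2\beta,\qquad \alpha'=2\la\beta-av,\qquad \beta'=\psi-2\la\alpha-bv,
\end{equation}
and the vertical component $v$ satisfies
\begin{equation}
\label{eq:jacobi}
v'''+(4\la^2+4K+2b)\,v'+2\,(b'+\mu-2\la a)\,v=0.
\end{equation}
Moreover, the function $\mathcal{E}:=vv''-\frac12(v')^2+(2\la^2+2K+b)\,v^2$ satisfies $\mathcal{E}'=\mathcal{R}\,v^2$, where
\begin{equation}
\label{eq:drift}
\mathcal{R}:=8\la\esc{\tau Z,Z}+2\,dK(Z)-3\esc{(\nabla_Z\tau)Z,JZ}+2\esc{(\nabla_{JZ}\tau)Z,Z}.
\end{equation}
\end{lemma}

\begin{proof}
Along each curve, $V$ only depends on the first derivative of the initial data, so we may assume that $F$ is smooth. The equations \eqref{eq:system} are the components of
\[
\nabla_ZV-\nabla_VZ=\tor(Z,V)=2\beta\,T-v\,\tau Z.
\]
From $\nabla_ZZ=2\la JZ$ we get $R(V,Z)Z=-\psi'JZ$, and so $\psi'=-4K\beta-\mu v$. Differentiating $\beta'$ now gives \eqref{eq:jacobi}. It follows that $\mathcal{E}'=(2K'-b'-2\mu+4\la a)\,v^2$. Since $b'=\esc{(\nabla_Z\tau)Z,JZ}-4\la a$, formula \eqref{eq:drift} is a consequence of \eqref{eq:bianchi}.
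\end{proof}

\subsection{Stationary surfaces}

By a \emph{stationary surface} we mean a compact, connected, oriented $C^2$ surface $\Sg$, embedded in $M$, which is a critical point of the area under volume-preserving variations. If an isoperimetric region in a closed manifold has $C^2$ boundary, then each component of the boundary is stationary.

The \emph{singular set} is $\Sg_0:=\{N_h=0\}$, and the other points of $\Sg$ are \emph{regular}. On the regular set we have the $C^1$ fields $\nu_h:=N_h/|N_h|$ and $J\nu_h$. The integral curves of $\pm J\nu_h$ are the \emph{characteristic curves}. The following description is due to Cheng, Hwang, Malchiodi and Yang \cite[Thm.~B and Sect.~3]{chmy}. For general contact $3$-manifolds see \cite[Sects.~4 and 5]{galli}.

\begin{theorem}
\label{th:structure}
For a stationary surface $\Sg$ there is $\la\in\rr$ such that the integral curves of $J\nu_h$ are $\la$-curves. The set $\Sg_0$ consists of finitely many points and closed $C^1$ curves. Moreover:
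\begin{itemize}
\item[(i)] If $p\in\Sg_0$ is isolated then, for one choice of sign, the short $(\pm\la)$-curves leaving $p$ in all horizontal directions are characteristic and fill a neighborhood of $p$ in $\Sg$.
\item[(ii)] The field $J\nu_h$ extends continuously to a singular curve from each side. The two extensions are opposite and transversal to the curve.
\end{itemize}
\end{theorem}

The next lemma is proved for $\mathbb{H}^1$ in \cite[Thm.~4.17 and Prop.~4.20]{rr}. We check that it holds in our setting.

\begin{lemma}
\label{lem:orthogonal}
A singular curve $\Ga$ of a stationary surface is $C^2$, and the characteristic curves meet it orthogonally.
\end{lemma}

\begin{proof}
The first variation of the area with velocity $uN$ is the sum of a mean curvature term and $-\int_{\Sg\setminus\Sg_0}\divv_\Sg(u\,\nu_h^\top)\,d\Sg$, see \cite[Sect.~3]{galli}. By Theorem~\ref{th:structure}~(ii), the contribution of $\Ga$ to this integral is $\pm2\int_\Ga u\esc{\nu_h,n}$, where $\nu_h$ and the conormal $n$ are taken from one side. Choosing $u$ concentrated near $\Ga$ we get $\esc{\nu_h,n}=0$, which is the orthogonality.

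Consider a characteristic curve ending at $q\in\Ga$. Let $F$ be the family of characteristic curves through a transversal $C^1$ arc of regular points, continued as curves of constant curvature. Before reaching $q$, the field $V$ is tangent to $\Sg$ and transversal to $Z$. Hence $v\neq0$ and $|\beta|\,|N_h|=|v|\,|\esc{N,T}|$.

The $C^1$ tangent field $JN$ vanishes on $\Ga$. Its contraction with $d\Sg$ is $\pm\eta|_\Sg$, so it has divergence $\pm2$ at $q$. As it is parallel to the characteristic curve, we have $|N_h|=(2+o(1))\,d$ at distance $d$ from $q$ along this curve. Thus $|v'/v|=(1+o(1))/d$, which means that $v$ has a simple zero at $q$. So $\beta\neq0$ there, and $F$ is an immersion.

Take a $C^1$ function on $M$ that vanishes on $\Ga$ and has non-zero derivative along $Z$ at $q$. The implicit function theorem shows that $F(\eps,\cdot)$ meets $\Ga$ at a time $\ell(\eps)$ of class $C^1$. Therefore $F(\eps,\ell(\eps))$ is a regular $C^1$ parameterization of $\Ga$, in which the unit tangent $\pm JZ(\eps,\ell(\eps))$ is $C^1$.
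\end{proof}

\section{Small stationary surfaces}
\label{sec:small}

In this section we determine the geometry of $M$ at a point $p$ where stationary surfaces concentrate. We first exclude singular curves, and then we analyze the curves leaving an isolated singular point. All the constants, including those in $O(\cdot)$, depend only on the geometry of a fixed compact neighborhood of $p$.

\begin{lemma}
\label{lem:simple}
Let $\Sg$ be a stationary surface. Let $F(\eps,s)$ be the family of characteristic curves leaving an isolated singular point, or leaving a singular curve orthogonally on one side. Suppose that, for some $\eps_0$, the first positive zero of $v$ exists and is simple. Then, for $\eps$ close to $\eps_0$, the first positive zero $\ell(\eps)$ is a $C^1$ function, the point $F(\eps,\ell(\eps))$ lies on a singular curve, and
\begin{equation}
\label{eq:ell}
\frac{d\ell}{d\eps}=\int_0^{\ell}a\,v\,ds.
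\end{equation}
\end{lemma}

\begin{proof}
Each curve stays in $\Sg$ until it meets a singular point, and $V$ is tangent to $\Sg$ up to and including that moment. At a singular point, tangency forces $v=0$. At a regular point, tangency and $v=0$ force $\beta=0$, that is, $v'=0$. So a simple first zero of $v$ occurs exactly at the first singular point. This zero persists for nearby $\eps$, and $\ell$ is continuous.

Since $\beta\neq0$, the map $F$ is an immersion near $(\eps_0,\ell(\eps_0))$. Thus the singular points $F(\eps,\ell(\eps))$ are distinct, and they lie on a singular curve. As in Lemma~\ref{lem:orthogonal}, the function $\ell$ is $C^1$. The vector $V+(d\ell/d\eps)\,Z$ is tangent to the singular curve, hence orthogonal to $Z$, and so $d\ell/d\eps=-\alpha(\ell)$. Finally, $\alpha'=\la v'-av$ and $\alpha(0)=v(0)=v(\ell)=0$, which gives \eqref{eq:ell}.
\end{proof}

To locate the zeros of $v$ we compare \eqref{eq:jacobi} with the corresponding equation in $\mathbb{H}^1$.

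\begin{lemma}
\label{lem:comparison}
Along a $\la$-curve with $\la>0$ large, let $w_1$ and $w_2$ be the solutions of \eqref{eq:jacobi} whose initial data $(w,w',w'')$ are $(0,1,0)$ and $(0,0,1)$. For $0<s\leq4/\la$ we have
\begin{equation}
\label{eq:w}
w_1=\frac{\sin(2\la s)}{2\la}+O(s^3),\qquad w_2=\frac{\sin^2(\la s)}{2\la^2}+O(s^4).
\end{equation}
These expansions may be differentiated twice, each derivative lowering the order of the error by one. On $(0,2\pi/(3\la)]$ the function $w_2$ is positive, the quotient $w_1/w_2$ has negative derivative, and
\begin{equation}
\label{eq:quotient}
w_1/w_2=2\la\cot(\la s)+O(s).
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:jacobi} reads $w'''+4\la^2w'=O(1)\,w'+O(\la)\,w$. Fix $s_0\leq4/\la$ and rescale $[0,s_0]$ to $[0,1]$. We obtain a perturbation of size $O(s_0^2)$ of the equation $w'''+4\la^2s_0^2\,w'=0$, whose coefficient is bounded. Gronwall's inequality gives \eqref{eq:w} and the estimates for the derivatives. The remaining claims follow, since $\sin(\la s)$ is comparable to $\la s$ on the stated interval and $w_1'w_2-w_1w_2'=-\sin^2(\la s)/(2\la^2)+O(s^4)$.
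\end{proof}

The following virial argument replaces the fact, used in \cite[Thm.~4.11]{hr}, that a complete geodesic of a space form cannot remain in a small set.

\begin{lemma}
\label{lem:escape}
For every $L>0$ there is a neighborhood $O$ of $p$ with the following property. There is no $C^2$ horizontal curve $\ga:\rr\to O$ of unit speed whose curvature satisfies $|k-h|\leq L$ for some bounded $L$-Lipschitz function $h$.
\end{lemma}

\begin{proof}
In a Darboux chart centered at $p$ let $X:=x_1\ptl_{x_1}+x_2\ptl_{x_2}+2t\,\ptl_t$ and $f:=\eta(X)$. The flow of $X$ preserves $\h$, so that $U(f)=d\eta(U,X)=2\esc{JU,X}$ for horizontal $U$. We also have $X_p=0$ and $\nabla_UX=U$ for $U\in\h_p$. Along a curve as in the statement, the bounded Lipschitz function $G:=\esc{X,\dot\ga}-hf/2$ satisfies almost everywhere
\[
G'=\esc{\nabla_{\dot\ga}X,\dot\ga}+(k-h)\esc{X,J\dot\ga}-h'f/2.
\]
This is at least $1/2$ if $O$ is small enough in terms of $L$, which contradicts the boundedness of $G$.
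\end{proof}

\begin{proposition}
\label{prop:poles}
Let $\Sg_i$ be stationary surfaces converging to the point $p$ in Hausdorff distance, and let $\la_i$ be the constants in Theorem~\ref{th:structure}. Then $|\la_i|\to\infty$. For large $i$, the singular set of $\Sg_i$ is finite and non-empty.
\end{proposition}

\begin{proof}
In a Darboux chart centered at $p$, take a point of $\Sg_i$ where $|z|$ is maximal. There $T$ is tangent to $\Sg_i$, so the point is regular. Along the characteristic curve through it we have
\[
0\geq|\dot z|^2+z\cdot\ddot z\geq C^{-1}-C\,|z|\,(1+|\la_i|).
\]
Hence $|\la_i|\to\infty$. If $\Sg_i$ had no singular points, it would contain a $\la_i$-curve defined on $\rr$. For large $i$ this contradicts Lemma~\ref{lem:escape} with $h=2\la_i$.

Suppose now that $i$ is large and $\Sg_i$ contains a singular curve $\Ga(\eps)$. By Lemma~\ref{lem:orthogonal} it is a closed $C^2$ horizontal curve. We parameterize it by arc-length and call $k$ its curvature. After reversing the orientation of $\h$ if necessary, the characteristic curves leaving $\Ga$ are $\la$-curves with $\la=|\la_i|$. They form two families, with initial velocities $\sigma J\dot\Ga$, where $\sigma=\pm1$. At $s=0$ we have $\alpha=v=0$, $\beta=-\sigma$ and $\psi=k$. By \eqref{eq:system},
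\[
v=-2\sigma\,(w_1-\sigma k\,w_2).
\]

Consider the open set of parameters $\eps$ where $\sigma k>-\la$. Since $2\cot(2\pi/3)<-1$, Lemma~\ref{lem:comparison} shows that $v$ has a unique zero $\ell$ in $(0,2\pi/(3\la))$, that this zero is simple, and that
\[
\tilde h_\sigma:=2\la\cot(\la\ell)\quad\text{satisfies}\quad|\tilde h_\sigma-\sigma k|\leq1.
\]
In particular $|k|\,\ell\leq C$, and so $|v|\leq C\ell$ on $[0,\ell]$. From \eqref{eq:ell} we get $|d\ell/d\eps|\leq C\ell^2$. Therefore
\[
\Big|\frac{d\tilde h_\sigma}{d\eps}\Big|=\frac{2\la^2}{\sin^2(\la\ell)}\,\Big|\frac{d\ell}{d\eps}\Big|\leq C.
\]
Define $h_\sigma:=\max\{\tilde h_\sigma,0\}$ where $\sigma k>-\la$, and $h_\sigma:=0$ elsewhere. This function vanishes where $\sigma k\leq-1$. So it is $C$-Lipschitz along the whole of $\Ga$, and $|h_\sigma-\max\{\sigma k,0\}|\leq1$.

Then $h:=h_{1}-h_{-1}$ is periodic and $2C$-Lipschitz, with $|k-h|\leq2$. As $C$ does not depend on $i$, this contradicts Lemma~\ref{lem:escape} for large $i$.
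\end{proof}

We can now prove the main result of this section. Recall the components $A$, $B$ and $D$ defined in \eqref{eq:components}.

\begin{theorem}
\label{th:obstruction}
Let $M$ be a contact sub-Riemannian $3$-manifold. If a sequence of stationary surfaces converges in Hausdorff distance to a point $p$, then
\begin{equation}
\label{eq:obstruction}
A=B=D=0\quad\text{at } p.
\end{equation}
If $M$ is Sasakian then, in addition, the Hessian of $K$ on $\h_p$ is a multiple of the metric.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:poles}, the $i$-th surface has no singular curves and contains an isolated singular point $p_i$. After passing to a subsequence and choosing the orientation of $\h$, we may assume that the characteristic curves leaving $p_i$ are $\la$-curves with $\la=|\la_i|\to\infty$. Identify $\h_{p_i}$ with $\mathbb{C}$, and let $\ga_\theta$ be the one with initial velocity $e^{i\theta}$. For this family $V(0)=0$ and $\psi(0)=1$, so that $v=2w_2$.

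By Lemma~\ref{lem:comparison} we have $v>0$ on $(0,3/\la]$ and $v''>0$ on $[3/\la,7/(2\la)]$. In the latter interval $v'$ has a unique zero $s_\theta=\pi/\la+O(\la^{-3})$. If $v(s_\theta)$ were negative, the first positive zero of $v$ would be simple, and Lemma~\ref{lem:simple} would produce a singular curve. Hence $v(s_\theta)\geq0$, and so $\mathcal{E}(s_\theta)\geq0$. Since $\mathcal{E}(0)=0$, Lemma~\ref{lem:jacobi} gives
\[
\int_0^{s_\theta}\mathcal{R}\,v^2\,ds\geq0\qquad\text{for all }\theta.
\]
Put $u:=\la s$. As $v=\la^{-2}\big(\sin^2u+O(\la^{-2})\big)$, we deduce that
\begin{equation}
\label{eq:sign}
I(\theta):=\int_0^\pi\mathcal{R}\,\sin^4u\,du\geq-C\la^{-2}\sup|\mathcal{R}|.
\end{equation}

We expand $\mathcal{R}$ in a parallel frame along $\ga_\theta$. In this frame
\[
Z=e^{i(\theta+2u)},\qquad \zeta(s):=\int_0^sZ=\la^{-1}\sin u\;e^{i(\theta+u)}.
\]
The components of a smooth tensor $S$ at $\ga_\theta(s)$ are those of $(S+\nabla_{\zeta(s)}S)_{p_i}$, up to $O(\la^{-2})$. With $A,B,B_0,D$ evaluated at $p_i$, formula \eqref{eq:drift} becomes
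\begin{align*}
\mathcal{R}=\re\Big\{&8\la A\,e^{2i\theta}e^{4iu}+B\,e^{3i\theta}\big(8\sin u\;e^{5iu}-i\,e^{6iu}\big)\\
&+B_0\,e^{i\theta}\big(8\sin u\;e^{3iu}-5i\,e^{2iu}\big)+2D\,e^{i\theta}e^{2iu}\Big\}+O(\la^{-1}).
\end{align*}
The integrals of $e^{imu}\sin^4u$ over $[0,\pi]$ are $-\pi/4$, $\pi/16$ and $0$ for $m=2,4,6$. Those of $e^{imu}\sin^5u$ are $-5\pi i/32$ and $\pi i/32$ for $m=3,5$. The terms in $B_0$ cancel, and we obtain
\[
I(\theta)=\frac\pi2\,\re\Big\{-D\,e^{i\theta}+\la A\,e^{2i\theta}+\frac i2\,B\,e^{3i\theta}\Big\}+O(\la^{-1}).
\]
A function on the circle with mean zero which is bounded below by $-\delta$ has $L^1$ norm at most $4\pi\delta$, so its Fourier coefficients are $O(\delta)$. Since $\mathcal{R}=O(\la)$, inequality \eqref{eq:sign} shows that $D$, $\la A$ and $B$ are $O(\la^{-1})$ at $p_i$. Letting $i\to\infty$ we get \eqref{eq:obstruction}.

If $M$ is Sasakian then $\mathcal{R}=2\,dK(Z)=O(1)$. Moreover $T(K)=0$, so the Hessian of $K$ is symmetric on $\h$. We write it as $\nabla^2K(U,U')=\kappa\re(U\overline{U'})+\re(Q\,UU')$, with $\kappa$ real. Then
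\[
\mathcal{R}=2\re\big\{D\,e^{i(\theta+2u)}+\la^{-1}Q\sin u\;e^{i(2\theta+3u)}\big\}+2\la^{-1}\kappa\sin u\cos u+O(\la^{-2}).
\]
The term in $\kappa$ does not contribute to $I$, and therefore
\[
I(\theta)=-\frac\pi2\,\re\Big\{D\,e^{i\theta}+\frac{5i}{8\la}\,Q\,e^{2i\theta}\Big\}+O(\la^{-2}).
\]
Now \eqref{eq:sign} gives $Q=O(\la^{-1})$ at $p_i$, and so $Q=0$ at $p$.
\end{proof}

In particular, the construction in \cite{hr} characterizes the spaces where it was carried out.

\begin{corollary}
A complete contact sub-Riemannian $3$-manifold is Sasakian with constant Webster curvature if and only if each of its points is a limit of stationary surfaces.
\end{corollary}

\begin{proof}
In a Sasakian space form, the Pansu spheres with pole $p$ and large mean curvature are embedded and stationary, and they converge to $p$, see \cite[Thm.~3.3 and Ex.~4.6]{hr}. Conversely, if \eqref{eq:obstruction} holds everywhere, then $\tau=0$ and $K$ is constant along horizontal curves. Hence $K$ is constant.
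\end{proof}

\section{Isoperimetric regions of small volume}
\label{sec:generic}

To apply Theorem~\ref{th:obstruction} to the isoperimetric problem we need the next estimate. Its proof is given in Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lem:diameter}
Let $M$ be closed. There is $C>0$ such that, for any isoperimetric region $\Om$ of sufficiently small volume, each connected subset of $\ptl\Om$ has diameter at most $C\,|\Om|^{1/4}$.
\end{lemma}

\begin{theorem}
\label{th:generic}
Let $M$ be a closed contact sub-Riemannian $3$-manifold. Assume one of the following:
\begin{itemize}
\item[(i)] no point of $M$ satisfies \eqref{eq:obstruction};
\item[(ii)] $M$ is Sasakian, and at no critical point of $K$ is the Hessian on $\h$ a multiple of the metric.
\end{itemize}
Then there is $v_0>0$ such that no isoperimetric region of volume in $(0,v_0)$ has $C^2$ boundary. For any closed contact $3$-manifold $(M,\h)$, condition \emph{(i)} holds on an open and dense set of metrics in the $C^\infty$ topology.
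\end{theorem}

\begin{proof}
Suppose that there are isoperimetric regions with $C^2$ boundary whose volumes tend to $0$. Choose a boundary component of each of them. These are stationary surfaces and, by Lemma~\ref{lem:diameter}, a subsequence converges to a point. This contradicts Theorem~\ref{th:obstruction} under either hypothesis.

Condition (i) is open because $M$ is compact. To see that it is dense, fix a metric and consider all the metrics with the same normalized form $\eta$. They are the sections of a fiber bundle with two-dimensional fibers. In a Darboux chart take the horizontal frame $X_1=\ptl_{x_1}+x_2\ptl_t$, $X_2=\ptl_{x_2}-x_1\ptl_t$, which commutes with $T$. A section is a positive matrix $G$ of determinant $1$, and $\esc{\tau X_j,X_k}=\frac12\,\ptl_tG_{jk}$. So $A=0$ means that $\ptl_tG=0$, which amounts to two independent conditions on the $1$-jet of $G$.

Where $A=0$, the tensors $\nabla_{X_l}\tau$ have matrices $\frac12X_l\ptl_tG$. By choosing the $2$-jet of $G$, these can be made any pair of symmetric matrices that are trace-free with respect to $G$. Hence $B=0$ imposes two further independent conditions. Thus $\{A=B=0\}$ is a submanifold of codimension $4$ of the bundle of $2$-jets. Since $\dim M=3$, Thom's transversality theorem shows that the sections whose $2$-jets avoid it are dense.
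\end{proof}

\begin{example}
If $M$ is locally homogeneous and not Sasakian, then $|A|$ is a positive constant and (i) holds. This covers the compact quotients of the roto-translation group. It also covers all non-round left-invariant metrics on the standard contact distribution of $\mathbb{S}^3=\mathrm{SU}(2)$.
\end{example}

\begin{example}
Let $S$ be the ellipsoid $\sum_j a_jx_j^2=1$ in $\rr^3$, where the $a_j>0$ are distinct and none is the sum of the other two. Consider the Hopf bundle over $S$, with a connection whose curvature is a constant multiple of the area form. Lifting the metric of $S$ gives a Sasakian structure on $\mathbb{S}^3$, for which $4K$ is the Gauss curvature $a_1a_2a_3\,(\sum_ja_j^2x_j^2)^{-2}$. The critical points of this function on $S$ are the six vertices. Near those on the third axis,
\[
\textstyle\sum_ja_j^2x_j^2=a_3+a_1(a_1-a_3)\,x_1^2+a_2(a_2-a_3)\,x_2^2.
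\]
The two coefficients differ by $(a_1-a_2)(a_1+a_2-a_3)\neq0$, and the other vertices are similar. So (ii) holds. Hence $C^2$ regularity fails for analytic Sasakian structures arbitrarily close to the standard one.
\end{example}

\begin{remark}
Theorem~\ref{th:generic} does not determine the optimal regularity of small isoperimetric regions. In particular, we do not know whether they are always $C^1$. Without the restriction on the volume they are not, as we show next.
\end{remark}

\section{Isoperimetric regions with nowhere $C^1$ boundary}
\label{sec:nowhere}

We say that a surface is \emph{nowhere $C^1$} if none of its non-empty open subsets is a $C^1$ surface. In this section we first construct such a torus made of integral curves of an analytic horizontal field. Then we place it inside closed manifolds as an isoperimetric boundary.

Let $\mathbb{T}^2=(\rr/2\pi\zz)^2$ have coordinates $(s,x)$. On $\mathbb{T}^2\times\rr$ consider the contact distribution $\ker(dx-y\,ds)$ and the horizontal field
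\begin{equation}
\label{eq:field}
Z_0:=\ptl_s+y\,\ptl_x+(3y-2\sin x)\cos x\;\ptl_y.
\end{equation}
The circles $\{x=0,\,y=0\}$ and $\{x=\pi,\,y=0\}$ are a repelling and an attracting closed orbit of $Z_0$. An open set of orbits runs from the first to the second, and we are free to select among them.

\begin{proposition}
\label{prop:torus}
There is a Lipschitz function $u:\mathbb{T}^2\to(-2,2)$ whose graph $\Sg=\{y=u\}$ is nowhere $C^1$ and is tangent to $Z_0$ almost everywhere.
\end{proposition}

\begin{proof}
Put $w:=y-\sin x$. Then $Z_0(w)=2w\cos x$ and $Z_0(\sin x-w)=(\sin x-w)\cos x$. So $w/(\sin x-w)^2$ is a first integral. Let $\Phi$ be the analytic solution of $\Phi(\xi)-1=\xi\,(2-\Phi(\xi))^2$ near $\xi=0$ with $\Phi(0)=1$. Note that $\Phi'(0)=1$. For $0<x<\pi$ and $|c|<\delta$, with $\delta$ small, the first integral takes the value $c$ on
\[
y=\Upsilon(x,c):=\sin x\;\Phi(c\sin x).
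\]
We have
\[
\tfrac12\sin x<\Upsilon<\tfrac32\sin x,\qquad 0<\ptl_c\Upsilon\leq2\sin^2x,\qquad|\ptl_x\Upsilon|\leq2.
\]
Define $\Theta(x,c):=\int_{\pi/2}^xd\xi/\Upsilon(\xi,c)$. Although $\Theta$ is unbounded, the previous estimates give $|\ptl_c\Theta|\leq4\pi$. The map
\[
\Psi(\sigma,x,c):=\big(\sigma+\Theta(x,c),\,x,\,\Upsilon(x,c)\big)
\]
is a diffeomorphism from $(\rr/2\pi\zz)\times(0,\pi)\times(-\delta,\delta)$ onto an open set, and $\ptl_x\Psi=Z_0/\Upsilon$.

Choose $\varphi:\rr/2\pi\zz\to(-\delta,\delta)$ with Lipschitz constant at most $1/(8\pi)$ and not differentiable on a dense set. For each $x$, the map $\sigma\mapsto\sigma+\Theta(x,\varphi(\sigma))$ is a homeomorphism of the circle with slopes in $[1/2,3/2]$. Its inverse $\sigma(s,x)$ is locally Lipschitz, with $|\ptl_s\sigma|\leq2$ and $|\ptl_x\sigma|\leq4/\sin x$. Hence $\Psi(\{c=\varphi(\sigma)\})$ is the graph of
\[
u(s,x):=\Upsilon\big(x,\varphi(\sigma(s,x))\big).
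\]
The gradient of $u$ is bounded, because $\ptl_c\Upsilon\leq2\sin^2x$. We set $u=0$ for $x=0,\pi$, and we extend it by $u(s,-x)=-u(s,x)$. This gives a Lipschitz function on $\mathbb{T}^2$.

The field $Z_0$ is invariant under $(s,x,y)\mapsto(s,-x,-y)$. So $\Sg$ is a union of orbits of $Z_0$, and it is tangent to $Z_0$ wherever $u$ is differentiable. If $\Sg$ were $C^1$ near a point with $0<x<\pi$, then so would be the Lipschitz graph $\{c=\varphi(\sigma)\}$, and $\varphi$ would be $C^1$ on an interval. By symmetry and density, $\Sg$ is nowhere $C^1$.
\end{proof}

Give $\mathbb{T}^2\times\rr$ the metric for which $Z_0$ and $\ptl_y$ are orthonormal. Then $\eta=\pm2\,(dx-y\,ds)$, the volume element is $2\,ds\,dx\,dy$, and $\divv\ptl_y=0$. The upward normal to $\Sg$ is orthogonal to $Z_0$, so that $|N_h|=\esc{N,\ptl_y}$ almost everywhere. In other words, $\ptl_y$ calibrates $\Sg$, and the area of $\Sg$ equals $8\pi^2$.

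\begin{theorem}
\label{th:every}
Every closed contact $3$-manifold $(M,\h)$ has a smooth sub-Riemannian metric for which, for a certain volume, the isoperimetric region is unique and is bounded by a nowhere $C^1$ Lipschitz torus.
\end{theorem}

\begin{proof}
A knot transversal to $\h$ has a tubular neighborhood in which $\h=\ker(d\vartheta+r^2d\phi)$, where $\vartheta$ runs along the knot and $(r,\phi)$ are polar coordinates in a small disk \cite[Sect.~2.5]{geiges}. For an integer $n$ put $s:=\vartheta$, $x:=\phi+n\vartheta$ and $y:=n-r^{-2}$. Then $\h=\ker(dx-y\,ds)$ off the knot, and for large $n$ the neighborhood contains $\mathbb{T}^2\times[-4,4]$. Take a metric $g$ on $\h$ that agrees with the one above on $\{|y|\leq3\}$.

The torus $\Sg$ divides $M$ into two connected open sets. Let $\Om$ be the one containing the knot. Let $U:=\chi(y)\,\ptl_y$, where $\chi:\rr\to[0,1]$ is smooth, supported in $(-3,3)$, and equal to $1$ on $[-2,2]$. Then $\divv U$ is supported in a compact set $G\subset M\setminus\Sg$, and
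\[
P(\Om)=8\pi^2=\int_\Om\divv U.
\]
Choose a smooth function $f\geq0$ whose zero set is exactly $\Sg$. After adding a bump supported in $\Om$, we may assume that $\int_\Om f^4\neq\int_{M\setminus\Om}f^4$. For the metric $g_t:=(1+tf)^2g$, the volume element is multiplied by $(1+tf)^4$ and the perimeter measure by $(1+tf)^3$. In particular $P_t(\Om)=8\pi^2$.

Suppose that $t_i\to\infty$, and that $E_i$ has the same $g_{t_i}$-volume as $\Om$ and satisfies $P_{t_i}(E_i)\leq8\pi^2$. It suffices to prove that, along a subsequence, $E_i=\Om$ up to null sets.

We have $|\ptl E_i|(G')\to0$ for every compact set $G'\subset M\setminus\Sg$. By \eqref{eq:chain}, a subsequence of the $E_i$ converges in measure to one of the sets $\emptyset$, $\Om$, $M\setminus\Om$ or $M$. Dividing the volume constraint by $t_i^4$, we see that $f^4$ has the same integral over the limit as over $\Om$. So the limit is $\Om$.

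Applying \eqref{eq:chain} on both sides of $\Sg$, we now find a compact set $G'\subset M\setminus\Sg$ such that $|(E_i\triangle\Om)\cap G|\leq C\,|\ptl E_i|(G')$ for large $i$. Therefore
\[
P(E_i)\geq\int_{E_i}\divv U\geq8\pi^2-C\,|\ptl E_i|(G').
\]
Since $f$ has a positive minimum on $G'$, for large $i$ we obtain
\[
0\geq P_{t_i}(E_i)-8\pi^2\geq t_i\int f\,d|\ptl E_i|-C\,|\ptl E_i|(G')\geq\frac{t_i}2\int f\,d|\ptl E_i|.
\]
Hence $|\ptl E_i|$ vanishes off $\Sg$. So each side of $\Sg$ is, up to a null set, either contained in $E_i$ or disjoint from it. As $E_i\to\Om$, we conclude that $E_i=\Om$.
\end{proof}

The conformal factor in this proof was adapted to $\Sg$. The next example shows that the phenomenon does not depend on such a choice. On $M_n:=\mathbb{T}^2\times(\rr/2\pi n\zz)$, with coordinates $(s,x,z)$, consider the contact distribution $\ker(\cos z\,dx-\sin z\,ds)$. We give it the real analytic metric with orthonormal frame
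\[
Z_1:=\cos z\;\ptl_s+\sin z\;\ptl_x+\cos x\cos^2z\,(3\sin z-2\sin x\cos z)\,\ptl_z,\qquad Y:=\ptl_z.
\]

\begin{theorem}
\label{th:analytic}
For large $n$, the real analytic manifold $M_n$ has an isoperimetric region of volume $|M_n|/2$ whose boundary consists of two nowhere $C^1$ Lipschitz tori.
\end{theorem}

\begin{proof}
The volume element is $2\,ds\,dx\,dz$, so that $\divv Y=0$. The translation $z\mapsto z+\pi$ preserves $Y$ and changes the sign of $Z_1$. On $\{|z|<\pi/2\}$, the substitution $y=\tan z$ turns $Z_1$ into $(\cos z)\,Z_0$. With $u$ as in Proposition~\ref{prop:torus}, let
\[
\Om:=\{\arctan u<z<\arctan u+n\pi\}.
\]
Both boundary tori are nowhere $C^1$, and they are tangent to $Z_1$ almost everywhere. So they are calibrated by $Y$, and each has area $\omega:=8\pi^2$. Clearly $|\Om|=|M_n|/2$.

Let $E$ satisfy $|E|=|M_n|/2$ and $P(E)\leq2\omega$. We must prove that $P(E)=2\omega$. Divide $M_n$ into the $n$ isometric slabs $Q_j:=\{2\pi j\leq z\leq2\pi(j+1)\}$. By \eqref{eq:chain}, applied to each slab inside the union of it and its two neighbors,
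\[
\sum_j\min\{|Q_j\cap E|,|Q_j\setminus E|\}\leq C,
\]
with $C$ independent of $n$. So, for large $n$, the set $E$ fills more than half of $Q_j$ for at least $n/3$ indices, and less than half of it for at least $n/3$ indices. It follows that there are two slabs $Q$ and $Q'$ with $|Q\cap E|\leq C/n$ and $|Q'\setminus E|\leq C/n$.

Let $e(z)\in[0,\omega]$ be twice the Lebesgue area of the slice of $E$ at height $z$. Testing the perimeter with fields $\chi(z)\,Y$, we see that the variation of $e$ on an open interval $I$ is at most $|\ptl E|(\{z\in I\})$.

Let $z_0$ be the middle height of $Q$. For $0<\rho<\pi$ put $S_\rho:=\{|z-z_0|<\rho\}$ and $m(\rho):=|E\cap S_\rho|$. We claim that
\begin{equation}
\label{eq:slice}
|\ptl E|(S_\rho)\geq m'(\rho)=e(z_0-\rho)+e(z_0+\rho)
\end{equation}
for a set of $\rho$ of positive measure. Otherwise $m>0$, and \eqref{eq:isop} together with \eqref{eq:cut} gives $m^{3/4}\leq Cm'$ almost everywhere. The constant is independent of $n$, since $Q$ can be regarded as a subset of $M_2$. Then $m(\pi)\geq C^{-1}$, which is false for large $n$.

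The same argument applies to the complement of $E$ in $Q'$. Thus there are continuity points $z_1<z_2<z_3<z_4<z_1+2\pi n$ of $e$ such that
\[
|\ptl E|(\{z_1<z<z_2\})\geq e(z_1)+e(z_2),\qquad|\ptl E|(\{z_3<z<z_4\})\geq2\omega-e(z_3)-e(z_4).
\]
The two remaining intervals contribute at least $e(z_3)-e(z_2)$ and $e(z_4)-e(z_1)$. Adding the four contributions we get $P(E)\geq2\omega$.
\end{proof}

\begin{remark}
The boundaries in both theorems are foliated by smooth characteristic curves, in agreement with \cite{galli2}. The loss of regularity occurs across these curves.
\end{remark}

\appendix
\section{Proof of the diameter estimate}
\label{sec:appendix}

Here we prove Lemma~\ref{lem:diameter}. The argument is a scale-invariant form of the usual density estimates, compare \cite{lr,gr}. Put $r:=|\Om|^{1/4}$. All the constants below are independent of $\Om$ and $r$. Comparison with the dilates of a fixed domain in a Darboux chart gives $P(\Om)\leq Cr^3$.

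We first find a ball $B(q,r)$ with $|\Om\cap B(q,r)|\geq c_0r^4$. Cover $M$ by balls of radius $r$ with bounded overlap, and let $m_j$ be the volumes of their intersections with $\Om$. If $m_j\leq\delta r^4$ for all $j$, with $\delta$ small, then \eqref{eq:relative} gives
\[
r^4\leq\sum_jm_j\leq\delta^{1/4}r\sum_jm_j^{3/4}\leq C\delta^{1/4}r\,P(\Om)\leq C\delta^{1/4}r^4.
\]
This is impossible for small $\delta$, so the ball exists.

Next we claim that there is $\delta>0$ such that
\begin{equation}
\label{eq:deform}
P(\Om)\leq P(E)+C\,m/r\qquad\text{whenever }E\subset\Om\text{ and }m:=|\Om\setminus E|\leq\delta r^4.
\end{equation}
Use a Darboux chart centered at $q$, obtained from a fixed finite atlas by a Heisenberg translation. In it $B(q,r)\subset\{|z|\leq Lr,\ |t|\leq Lr^2\}$ for a uniform constant $L$. Fix a compactly supported smooth function $\phi(z,t)$ with $\ptl_t\phi=1$ on $\{|z|\leq L,\ |t|\leq L\}$ and $\ptl_t\phi\geq-c_0/4$ everywhere. Let $\varphi_s$ be the flow of the contact field $X$ with $\eta(X)=r^2\phi(z/r,t/r^2)$.

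The dilation $(z,t)\mapsto(rz,r^2t)$ conjugates $\varphi_s$ to a fixed contact flow. Hence, uniformly in $r$, the map $\varphi_s$ changes horizontal lengths and perimeters by factors $1+O(s)$, and its Jacobian is $1+2s\,(\ptl_t\phi)(z/r,t/r^2)+O(s^2)$. If $\delta\leq c_0/2$, then for $s$ in a fixed interval $[0,s_0]$ we get
\[
|\varphi_s(E)|\geq|E|+2s\Big(\frac{c_0}2-\frac{c_0}4\Big)r^4-Cs^2r^4\geq|E|+\frac{c_0}4\,s\,r^4.
\]
For small $\delta$ there is then $s\leq4m/(c_0r^4)$ with $|\varphi_s(E)|=|\Om|$. By minimality $P(\Om)\leq(1+Cm/r^4)\,P(E)$. Together with $P(\Om)\leq Cr^3$, this proves \eqref{eq:deform}.

Finally, take $p\in\ptl\Om$ and let $m(\rho):=|\Om\cap B(p,\rho)|$, which is positive for $\rho>0$. Suppose that $m(r)\leq\delta r^4$. By \eqref{eq:isop}, \eqref{eq:cut} and \eqref{eq:deform}, for almost every $\rho<r$,
\[
C^{-1}m^{3/4}\leq P(\Om\cap B(p,\rho))\leq P(\Om)-P(\Om\setminus B(p,\rho))+2m'\leq C\delta^{1/4}m^{3/4}+2m'.
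\]
After decreasing $\delta$ we obtain $(m^{1/4})'\geq C^{-1}$. So in all cases $|\Om\cap B(p,r)|\geq c_1r^4$, with a uniform $c_1>0$. Since $|\Om|=r^4$, the set $\ptl\Om$ contains at most $1/c_1$ points at mutual distances greater than $2r$. It is therefore covered by at most $1/c_1$ closed balls of radius $2r$, and each of its connected subsets has diameter at most $4r/c_1$. \qed

\end{document}
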